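\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=27mm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{thmA}{THEOREM A}
\newtheorem*{thmB}{THEOREM B}
\newtheorem*{thmC}{THEOREM C}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Lin}{\operatorname{Lin}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PSU}{\operatorname{PSU}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}
\newcommand{\bS}{\mathbf S}
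\newcommand{\bT}{\mathbf T}
\newcommand{\bV}{\mathbf V}
\newcommand{\bY}{\mathbf Y}
\newcommand{\CB}{\mathbf C}
\newcommand{\NB}{\mathbf N}
\newcommand{\ZB}{\mathbf Z}
\newcommand{\eps}{\epsilon}
\newcommand{\Up}{\Upsilon}
\newcommand{\tL}{\tilde\Lambda}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Fields of values of primitive characters]{Fields of values of primitive characters\\ and the inductive Feit condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-linear primitive irreducible character of a finite group has the same field of values as some irreducible character of a proper subgroup. Boltje, Kleshchev, Navarro and Tiep obtained this, with a self-normalizing subgroup, for groups whose composition factors satisfy the {\sl inductive Feit condition}. We also show that this condition is false for infinitely many simple groups.
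\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The values of an irreducible character $\chi$ of a finite group $G$ generate an abelian number field $\Q(\chi)$. It has been known since Blichfeldt and Burnside that the irrationalities in this field force $G$ to contain certain subgroups. R.~Brauer returned to the subject in Problem 41 of \cite{Br}, and in 1980 W.~Feit \cite{Fe} asked whether the conductor of $\Q(\chi)$ is always the order of an element of $G$. For solvable groups, this was answered in \cite{AC} and \cite{FT}.

R.~Boltje, A.~Kleshchev, G.~Navarro and P.~H.~Tiep \cite{BKNT} proposed that much more is true: for a non-linear primitive character, the whole field $\Q(\chi)$ should be found in a proper subgroup. Their main theorem provides a self-normalizing $H<G$ and $\psi\in\Irr(H)$ with $\Q(\psi)=\Q(\chi)$, on the hypothesis that the non-abelian composition factors of $G$ satisfy the inductive Feit condition. They checked this condition for the alternating groups, the sporadic groups and some groups of Lie type of rank one. C.~Tapp \cite{Ta} completed the groups $\PSL_2(q)$ and added the Suzuki groups.

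Our main result has no hypothesis on the composition factors.

\begin{thmA}
Let $G$ be a finite group, and let $\chi\in\Irr(G)$ be primitive with $\chi(1)>1$. Then there exist $H<G$ and $\psi\in\Irr(H)$ such that $\Q(\psi)=\Q(\chi)$.
\end{thmA}

In one respect this falls short of the conditional theorem of \cite{BKNT}: we do not prove that $H$ can be chosen self-normalizing. That property is not used in \cite[Corollary 4.8]{BKNT}, so the induction given there deduces Feit's conjecture from Theorem A. The converse deduction is not available, since a statement about conductors only gives a field containing $\Q(\chi)$. The difficulty in Theorem A is to obtain equality.

One would expect to prove Theorem A by checking the inductive Feit condition for the remaining simple groups. This is impossible.

\begin{thmB}
If $f\ge3$ is odd, then the simple group $\Sp_4(2^f)$ does not satisfy the inductive Feit condition.
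\end{thmB}

In particular, the hypothesis of \cite[Corollary B]{BKNT} fails for every group that involves $\Sp_4(8)$, and hence for all large alternating groups.

We replace the inductive condition by an alternative. Roughly speaking, a character $\theta$ of a quasi-simple group has an {\sl exact pair} if the Galois action on $\theta$ and on its extensions can be copied in a proper subgroup. It is {\sl small} if the Galois automorphisms of odd order act on it in a very restricted way. (See Definitions \ref{exact} and \ref{small}.)

\begin{thmC}
Let $S$ be a simple group of Lie type, possibly the Tits group, which is not isomorphic to an alternating group. Then every irreducible character of the universal covering group of $S$ has an exact pair or is small.
\end{thmC}

Exact pairs come mostly from Deligne--Lusztig varieties, through the work of Bonnaf\'e, Dat and Rouquier \cite{BR,BDR}. For a small character we never exhibit a subgroup. Its existence follows from a counting argument modulo $2$ (Proposition \ref{count}), which is modelled on the proof of the Brauer--Witt theorem. This avoids any computation of the extensions of cuspidal characters. Our proof uses the classification of the finite simple groups. It relies on \cite{BKNT} when $G$ has a non-nilpotent solvable quotient, and for the alternating and sporadic groups.

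\section{Galois action and Clifford theory}

Our notation for characters follows \cite{Is}. We write $\Lin(G)$ for the group of linear characters of $G$, and $\zeta_r$ for a primitive $r$-th root of unity.

Let $\cG={\rm Gal}(\Q^{\rm ab}/\Q)$. Then $\cG=\prod_rI_r$, where $r$ runs over the primes and $I_r\cong\Z_r^\times$ fixes the roots of unity of order prime to $r$. For odd $r$, the group $I_r$ is the direct product of a cyclic group of order $r-1$, whose elements we call {\bf tame}, and a procyclic pro-$r$ group, whose elements we call {\bf wild}. An element of a profinite abelian group is {\bf odd} if its pro-$2$ part is trivial.

\medskip
Let $\chi\in\Irr(G)$ be primitive, and fix a representation group $\hat G$ of $G$. For $H\le G$, let $\hat H$ be the inverse image of $H$ in $\hat G$. Suppose that $N\trianglelefteq G$, and let $\lambda$ be the irreducible constituent of $\chi_N$. By the theory of character triples \cite[Chapter 11]{Is}, we can write
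$$\chi=\Phi\Up\qquad\text{with }\Phi,\Up\in\Irr(\hat G),$$
where $\Up_{\hat N}$ is a multiple of a linear character $\omega$, and $\Phi_{\hat N}\,\omega=\lambda$. We are free to replace $(\Phi,\Up)$ by $(\Phi\delta^{-1},\Up\delta)$ for any $\delta\in\Lin(\hat G)$.

For $N\le H\le G$, put $\bar H=\hat H/[\hat N,\hat G]$. Then $Z=\bar N$ is central in $\bar G$. We view $\Up$ and the linear characters of $\hat G$ as characters of $\bar G$. The map $\xi\mapsto\Phi\xi$ is a bijection $\Irr(\bar H|\omega)\to\Irr(H|\lambda)$.

Let $\Lambda$ be the stabilizer of $\lambda$ in $\cG$. If $\sigma\in\Lambda$, then by Schur's lemma there is a unique $\nu_\sigma\in\Lin(\bar G)$ such that
$$\Phi^\sigma=\Phi\nu_\sigma\qquad\text{and}\qquad\omega^\sigma(\nu_\sigma)_Z=\omega .$$
The group $\cG\ltimes\Lin(\bar G)$ acts on the characters of each subgroup of $\bar G$, with $(\sigma,\nu)$ sending $\xi$ to $\xi^\sigma\nu$. The map $\sigma\mapsto\sigma^*=(\sigma,\nu_\sigma)$ embeds $\Lambda$ in this group. We denote its image by $\Lambda^*$.

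\begin{lem}\label{transfer}
Suppose that $N\le H\le G$, and that $\xi\in\Irr(\bar H|\omega)$ has the same stabilizer in $\Lambda^*$ as $\Up$. Then $\psi=\Phi\xi\in\Irr(H)$ satisfies $\Q(\psi)=\Q(\chi)$.
\end{lem}

\begin{proof}
Both $\chi_N$ and $\psi_N$ are multiples of $\lambda$, so an element of $\cG$ that fixes $\chi$ or $\psi$ lies in $\Lambda$. For $\sigma\in\Lambda$, we have $\psi^\sigma=\Phi\cdot\sigma^*\xi$ and $\chi^\sigma=\Phi\cdot\sigma^*\Up$.
\end{proof}

\section{Exact pairs and small characters}

Let $X$ be the universal covering group of a non-abelian simple group $S$, and let $\theta\in\Irr(X)$. The projective representation of $\Aut(X)_\theta$ associated with $\theta$ lifts to a representation group of $\Aut(X)_\theta$. Factoring out the part of the multiplier that acts trivially, we obtain a central extension
$$1\to Z_A\to A\to\Aut(X)_\theta\to1,$$
a homomorphism $X\to A$ with normal image $\bar X$, and a character $\tilde\theta\in\Irr(A)$ which is faithful on $Z_A$ and pulls back to $\theta$.

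If $\sigma\in\cG$ fixes $\theta$, then $\tilde\theta^\sigma=\tilde\theta\eps_\sigma$ for a unique $\eps_\sigma\in\Lin(A)$, by Gallagher's theorem. We say that $\sigma\in I_r$ fixes $\theta$ {\bf strongly} if it fixes $\theta$ and $\eps_\sigma$ has $r$-power order. Equivalently, for every prime $t\ne r$ and every $t$-element $h\in\Aut(X)_\theta$, the extensions of $\theta$ to $X\rtimes\la h\ra$ are fixed by $\sigma$. A wild element that fixes $\theta$ does so strongly, since on $I_r$ the $r'$-part of $\eps_\sigma$ is multiplicative in $\sigma$.

\begin{defi}\label{exact}
An {\bf exact pair} for $\theta$ consists of a subgroup $Z_A\le U<A$ and a character $\mu\in\Irr(U)$ with the following properties.
\begin{enumerate}[\rm(i)]
\item $A=\bar XU$, the restriction $\mu_{U\cap\bar X}$ is irreducible, and $\mu$ and $\tilde\theta$ lie over the same character of $Z_A$.
\item For all $\sigma\in\cG$ and $\eps\in\Lin(A)$, we have $\mu^\sigma=\mu\eps_U$ if and only if $\tilde\theta^\sigma=\tilde\theta\eps$.
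\end{enumerate}
\end{defi}

This is a weak form of \cite[Definition 3.1]{BKNT}. The important change is that only the automorphisms fixing $\theta$ are considered.

For a prime $r\ge7$, we shall need the following property of $\theta$.
\begin{quote}
$({\rm O}_r)$\ \ We have $r\nmid|\ZB(X)|$. Moreover, if $v\in X$ has order $r$ and $B\le\Aut(X)_\theta$ is an $r'$-group normalizing $\la v\ra$, then $\CB_X(B)$ has a cyclic subgroup of order $(r-1)_{2'}$ that normalizes $\la v\ra$ and acts faithfully on it.
\end{quote}

\begin{defi}\label{small}
We say that $\theta$ is {\bf small} if every odd prime $r$ satisfies one of the following conditions, and at most one prime $r\ge7$ satisfies neither {\rm(a)} nor {\rm(b)}.
\begin{enumerate}[\rm(a)]
\item $\zeta_r\in\Q(\theta)$.
\item Every element of $I_r$ fixes $\theta$ strongly.
\item Every odd element of $I_r$ fixes $\theta$ strongly, and either $r\le5$ or $({\rm O}_r)$ holds.
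\end{enumerate}
\end{defi}

We now return to the situation of Section 2. Suppose that $K/N\cong S^k$ is a non-abelian chief factor of $G$, and let $E$ be the derived subgroup of $\bar K$. Then $\bar K=EZ$, the group $E$ is a quotient of $X^k$, and $\bar G$ acts on $X^k$. The character $\Up_E$ is homogeneous, because $\chi_K$ is. Since $G$ permutes the $k$ factors transitively, we may identify them in such a way that the constituent of $\Up_E$ is $\theta^{\otimes k}$, with $\theta\in\Irr(X)$. Then $\bar G$ acts through $\Aut(X)_\theta\wr{\sf S}_k$. We call $\theta$ the character {\bf attached} to $K/N$.

Let $G^*$ be the fibre product of $\bar G$ and $A\wr{\sf S}_k$ over $\Aut(X)_\theta\wr{\sf S}_k$, and let $E^*\trianglelefteq G^*$ be the image of $X^k$. The natural character $\tilde\theta^{\otimes k}$ of $A\wr{\sf S}_k$ gives a character $\Theta$ of $G^*$ that is irreducible on $E^*$. By Gallagher's theorem,
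\begin{equation}\label{factor}
\Up=\Theta\,\Xi\qquad\text{with }\Xi\in\Irr(G^*/E^*).
\end{equation}
If $\sigma$ fixes $\theta$, then $\Theta^\sigma=\Theta\eps_\sigma^\otimes$, where $\eps^\otimes_\sigma$ is the linear character $((a_1,\dots,a_k),x)\mapsto\prod_i\eps_\sigma(a_i)$.

\begin{lem}\label{exactlemma}
If the character attached to some non-abelian chief factor of $G$ has an exact pair, then the conclusion of Theorem A holds for $\chi$.
\end{lem}

\begin{proof}
Let $(U,\mu)$ be the exact pair, let $U^*$ be the inverse image of $U\wr{\sf S}_k$ in $G^*$, and put $\xi=\mu^{\otimes k}\,\Xi_{U^*}$. We have $G^*=E^*U^*$, and $\mu^{\otimes k}$ is irreducible on $E^*\cap U^*$. Hence $\xi$ is irreducible. The group $Z$ and the kernel of $G^*\to\bar G$ act by the same scalars in $\xi$ as in $\Up$. Therefore $\xi\in\Irr(\bar H|\omega)$ for some $N\le H<G$.

Let $\sigma\in\Lambda$. If $\sigma^*$ fixes $\Up$, then $\sigma$ fixes $\theta$. If $\sigma^*$ fixes $\xi$, then $\sigma$ fixes $\mu_{U\cap\bar X}$, and again $\sigma$ fixes $\theta$, by Gallagher's theorem and Definition \ref{exact}(ii). So assume that $\theta^\sigma=\theta$. Then $\sigma$ multiplies both $\Theta$ and $\mu^{\otimes k}$ by $\eps_\sigma^\otimes$. Each of the equations $\sigma^*\Up=\Up$ and $\sigma^*\xi=\xi$ is therefore equivalent to $\Xi^\sigma\eps_\sigma^\otimes\nu_\sigma=\Xi$. Now apply Lemma \ref{transfer}.
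\end{proof}

The next lemma controls the characters $\nu_\sigma$. It is the point at which the chief factors below $N$ enter.

\begin{lem}\label{local}
Suppose that, for every non-abelian chief factor of $G$ below $N$, the attached character is small or the outer automorphism group of the simple factor is a $2$-group. Let $t$ be an odd prime, and let $\sigma\in\Lambda$ fix the roots of unity of $t$-power order. Then $\nu_\sigma$ has order prime to $t$.
\end{lem}

\begin{proof}
For such $\sigma$, the $t$-part of $\nu_\sigma$ is multiplicative in $\sigma$. So we may assume that $\sigma$ is a pro-$t$ element. Then $\sigma=\prod_{r\ne t}\sigma_r$, where $\sigma_r\in I_r$ is tame of $t$-power order and $\sigma_2=1$.

We argue by induction on $|N|$. Let $N/N_0$ be a chief factor of $G$, and let $\Phi_0$ and $\nu^0_\sigma$ be defined as in Section 2 for $N_0$. Then $\Phi=\Phi_0\Up_0$, where $\Up_0\in\Irr(\hat G)$ is scalar on $\hat N_0$ and irreducible on $\hat N$. We have $\Up_0^\sigma=\Up_0\eps$, where $\nu_\sigma=\nu_\sigma^0\eps$. It suffices to show that the $t$-part $\eps_t$ of $\eps$ is trivial. This is clear if $\Up_0$ is linear.

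Suppose that $N/N_0$ is non-abelian, with attached character $\theta$. Then $\sigma$ fixes $\theta$. As in \eqref{factor}, $\Up_0$ is the product of $\Theta$ and a linear character. So it is enough to see that $\eps_\sigma$ has trivial $t$-part. This $t$-part is trivial on $\bar XZ_A$, which settles the case where $\Out(X)$ is a $2$-group. Suppose that $\theta$ is small. If $r$ satisfies \ref{small}(a), then $\sigma$ fixes $\zeta_r$, and so $\sigma_r=1$. Otherwise $\sigma_r$ fixes $\theta$ strongly. Hence $\eps_\sigma$ has order prime to $t$.

Finally, suppose that $N/N_0$ is an abelian $u$-group, for a prime $u$, and that $\Up_0$ is not linear. Then $N/N_0$ is not cyclic, so $\hat N=[\hat N,\hat G]\hat N_0$. Since $\eps_t$ is trivial on $\hat N_0$, it is trivial on $\hat N$. We work modulo the kernel of $\Up_0$, where $\hat N$ is nilpotent. Let $g$ be a $t$-element. We claim that $\Up_0(x)\ne0$ for some $t$-element $x\in g\hat N$. If $u\ne t$, then $t\nmid\Up_0(1)$, and $x=g$ works. If $u=t$, then the Sylow $t$-subgroup $P$ of $\hat N$ acts irreducibly, so $\Up_0$ does not vanish on all of $gP$. This proves the claim. As $\sigma$ fixes $\Up_0(x)$, we obtain $\eps_t(g)=\eps(x)=1$.
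\end{proof}

\section{Proof of Theorem A}

In this section we deduce Theorem A from Theorem C. The main work is the following result on small characters. We keep the notation of Sections 2 and 3.

\begin{pro}\label{count}
Suppose that $K/N$ is a non-abelian chief factor of $G$, that $G/K$ is nilpotent, and that the attached character $\theta$ is small. Assume that the hypothesis of Lemma \ref{local} holds. Then there exist $N\le H<G$ with $H/N$ solvable, and $\psi\in\Irr(H)$, such that $\Q(\psi)=\Q(\chi)$.
\end{pro}

\begin{proof}
{\sc Step 1.} {\sl We enlarge the group $\Lambda^*$.}

Since $\chi$ is primitive, $\chi_K$ is irreducible, by \cite[Theorem 6.22]{Is}. Thus $\Up_E$ is irreducible, and $\Xi$ is linear in \eqref{factor}. Also, $\bar G/E$ is nilpotent. Let $D_r$ and $Z_r$ be the Sylow $r$-subgroups of $\Lin(\bar G)$ and $Z$. Then
$$\cG\ltimes\Lin(\bar G)=\prod_r\,(I_r\ltimes D_r).$$
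Let $\Lambda_r$ be the projection of $\Lambda^*$ to $I_r\ltimes D_r$, and put $\tL=\prod_r\Lambda_r$. This is an abelian group which contains $\Lambda^*$ and fixes $\omega$. By Lemma \ref{transfer}, it suffices to find a solvable subgroup of $\bar G$ containing $Z$, and an irreducible character of it over $\omega$, which has the same stabilizer in $\tL$ as $\Up$.

Let $r$ be odd. By Lemma \ref{local}, the projection $\Lambda_r\to I_r$ is injective, and its image is open. Write $\Lambda_r=T_r\times P_r$, where $T_r$ is the tame part and $P_r$ is the wild part. If $T_r\ne1$, then $H^1(T_r,D_r)=0$, and $T_r$ has no non-trivial fixed point on $D_r$. After changing $(\Phi,\Up)$ by an element of $D_r$, we may therefore assume that
\begin{equation}\label{untwist}
\text{if $T_r\ne1$, then $\Lambda_r\le I_r$ and $\omega$ is trivial on $Z_r$.}
\end{equation}

We shall use two remarks. First, if the image of $\tau\in\Lambda_r$ in $I_r$ fixes $\theta$ strongly, then $\tau\Up=\Up\eps$ with $\eps\in D_r$, by \eqref{factor}. Secondly, since $\tL$ is abelian, Gallagher's theorem gives the following for $\rho,\tau\in\tL$ and $\eps\in\Lin(\bar G)$:
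\begin{equation}\label{commute}
\text{if $\rho\Up=\Up$ and $\tau\Up=\Up\eps$, then the image of $\rho$ in $\cG$ fixes $\eps$.}
\end{equation}

\smallskip
{\sc Step 2.} {\sl The stabilizer of $\Up$.}

We divide the odd primes into three sets:
\begin{itemize}
\item $r\in\pi_0$ if $\Lambda_r$ fixes $\Up$;
\item $r\in\pi_1$ if some odd element of $\Lambda_r$ moves $\Up$;
\item $r\in\pi_2$ otherwise.
\end{itemize}
The sets $\pi_1$ and $\pi_2$ are finite. Put $\pi=\pi_0\cup\pi_1$. For $r\in\pi$, let $\Delta_r$ be the stabilizer of $\Up$ in $P_r$. Let $\Sigma$ be the product of $\Lambda_2$ and of the Sylow $2$-subgroups of the groups $T_r$ with $r\in\pi_2$. It acts on characters through a finite $2$-group. We claim that
\begin{equation}\label{stab}
\tL_\Up=\prod_{r\in\pi_0}\Lambda_r\times\prod_{r\in\pi_1}\Delta_r\times\prod_{r\in\pi_2}(\Lambda_r)_{2'}\times\Sigma_\Up .
\end{equation}

Suppose that $\rho=(\rho_r)\in\tL$ fixes $\Up$, and let $r\in\pi_1$. We first show that $\rho_r\in P_r$. If $r$ satisfies \ref{small}(a), this holds because $\rho$ fixes $\theta$, and hence $\zeta_r$. Otherwise, some odd $\tau\in\Lambda_r$ satisfies $\tau\Up=\Up\eps$ with $1\ne\eps\in D_r$, and we apply \eqref{commute}.

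Now the pro-$r$ part of $\rho$ fixes $\Up$. Its components at $2$ and at the other primes of $\pi_1$ are trivial, by what we have just shown. Its components at $\pi_0\cup\pi_2$ are odd, so they fix $\Up$. Hence $\rho_r$ fixes $\Up$, and \eqref{stab} follows.

\smallskip
{\sc Step 3.} {\sl The primes in $\pi_2$.}

If $r\in\pi_2$, then $T_r\ne1$. By \eqref{untwist}, we may factor out $Z_r$ and assume that $Z_r=1$.

Suppose that $T_r$ contains an element $\tau\ne1$ of odd order, so that $r\ge7$. As $\tau$ fixes $\Up$, the prime $r$ does not satisfy \ref{small}(a). Nor does it satisfy \ref{small}(b). Indeed, in that case every element of $\Lambda_r$ would multiply $\Up$ by a $\tau$-fixed element of $D_r$, by \eqref{commute}, and so would fix $\Up$. Hence there is at most one such prime, say $r_0$, and $({\rm O}_{r_0})$ holds.

If $r_0$ exists, let $\bar G_0/E$ be the Hall $r_0'$-subgroup of $\bar G/E$. Then $Z\le\bar G_0$. If $\rho\in\tL$ fixes $\Up_{\bar G_0}$, then $\rho\Up=\Up\eps$ with $\eps\in D_{r_0}$, and $\eps=1$ by \eqref{commute}. So we may replace $\bar G$ by $\bar G_0$. Thus we assume that every $r_0$-element of $\bar G$ lies in $E$.

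\smallskip
{\sc Step 4.} {\sl Counting modulo $2$.}

For $r\in\pi_1$, choose $\tau_r\in\Lambda_r$ as follows. If $\Delta_r<P_r$, take $\tau_r\in P_r\smallsetminus\Delta_r$ with $\tau_r^r\in\Delta_r$. Otherwise, take $1\ne\tau_r\in T_r$. Let $\Omega$ be the $\Sigma$-orbit of $\Up$, and define the generalized characters
$$\Up_1=\prod_{r\in\pi_1}(1-\tau_r)\,\Up\qquad\text{and}\qquad\Up_2=\sum_{\eta\in\Omega}\eta .$$
Both are fixed by $\Sigma_\Up$, and $[\Up_1,\Up_2]=1$ by \eqref{stab}.

Let $y\in\bar G$ be a $\pi$-element, and put $C=\CB_{\bar G}(y)$. Consider the subgroups $J=\la v\ra\rtimes Q$ of $C$, where $v$ is a $\pi_2$-element and $Q$ is a $2$-group containing $Z_2$. We claim that the characteristic function of the set of $\pi'$-elements of $C$ is a $\Z_{(2)}$-linear combination of the characters $(1_J)^C$.

The argument is that of Solomon's induction theorem \cite[(8.5), (8.10)]{Is}. These characters vanish outside the $\pi'$-elements, and by Mackey's formula their span is closed under products. If $z$ is a $\pi'$-element with odd part $v$, and $Q$ is a Sylow $2$-subgroup of $\NB_C(\la v\ra)$, then $(1_J)^C(z)$ is odd. So the span contains a function $f_z$ with $f_z(z)$ a unit. Expanding $\prod_z(f_z(z)-f_z)$, which vanishes on all $\pi'$-elements, proves the claim.

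For a generalized character $\eta$ of $\bar G$ and $\xi\in\Irr(J)$, put
$$b(\eta,\xi)=\frac1{|J|}\sum_{z\in J}\eta(yz)\overline{\xi(z)} .$$
This lies in the ring $R$ generated by the $|\bar G|_\pi$-th roots of unity. Sorting the elements of $\bar G$ by their $\pi$-parts and using the claim, we see that $1=[\Up_1,\Up_2]$ is a $\Z_{(2)}$-linear combination of sums
\begin{equation}\label{sum}
\sum_{\xi\in\Irr(J)}b(\Up_1,\xi)\,\overline{b(\Up_2,\xi)},
\end{equation}
for various $y$ and $J$. Let $\mathfrak p$ be a prime ideal of $R$ over $2$, and fix $y$ and $J$ such that \eqref{sum} is not in $\mathfrak p$.

The group $\Sigma$ acts trivially on $R$, and the characters in $D_2$ are trivial on $y$. Hence $b(\rho\eta,\rho\xi)=b(\eta,\xi)$ for $\rho\in\Sigma$. The summands in \eqref{sum} are thus constant on $\Sigma_\Up$-orbits, and these have $2$-power size. So there is a $\Sigma_\Up$-fixed $\xi\in\Irr(J)$ whose summand is not in $\mathfrak p$. If $\Sigma_\xi$ were larger than $\Sigma_\Up$, then all its orbits on $\Omega$ would have even size, and $b(\Up_2,\xi)$ would lie in $2R$. Therefore
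\begin{equation}\label{xi}
\Sigma_\xi=\Sigma_\Up\qquad\text{and}\qquad b(\Up_1,\xi)\ne0 .
\end{equation}
In particular, $\xi$ lies over $\omega_{Z_2}$.

\smallskip
{\sc Step 5.} {\sl The primes in $\pi$.}

Let $Y=Z_\pi\la y\ra$, an abelian group with Sylow subgroups $Y_r=Z_r\la y_r\ra$. We show that for each $r\in\pi$ there is $\beta_r\in\Irr(Y_r)$ over $\omega_{Z_r}$ whose stabilizer in $\Lambda_r$ is that of $\Up$.

For $\beta=\prod_r\beta_r\in\Irr(Y)$, let $m(\beta)=[\Up_{Y\times J},\beta\times\xi]$. Then
\begin{equation}\label{expand}
b(\Up_1,\xi)=\sum_\beta m(\beta)\prod_{r\in\pi_1}(\beta_r-\tau_r\beta_r)(y_r)\prod_{r\in\pi_0}\beta_r(y_r),
\end{equation}
and $m(\beta)$ is invariant under each $\Delta_r$. A character $\beta_r$ over $\omega_{Z_r}$ is determined by $x=\beta_r(y_r)$. A topological generator of $\Delta_r$ acts on this value by a map $x\mapsto x^ec$, where $1\ne e\in1+r\Z_r$ and $c$ is a root of unity of $r$-power order. This map has a fixed point among the roots of unity of $r$-power order. Since $r$ is odd, each of its orbits is therefore a coset of a group of roots of unity. So the sum over any orbit of length greater than one is zero. The same holds with $\tau_r\beta_r$ in place of $\beta_r$.

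By \eqref{xi} and \eqref{expand}, there is $\beta$ with $m(\beta)\ne0$ such that $\Delta_r$ fixes $\beta_r$ for all $r\in\pi$, and $\tau_r\beta_r\ne\beta_r$ for $r\in\pi_1$.

Let $r\in\pi_1$. If a non-trivial element of $T_r$ fixed $\beta_r$, then $\beta_r=1$ by \eqref{untwist}, and $\tau_r$ would fix it. So the stabilizer of $\beta_r$ lies in $P_r$, and it equals $\Delta_r$ by the choice of $\tau_r$. Let $r\in\pi_0$. If $T_r=1$, then $\Lambda_r=\Delta_r$ fixes $\beta_r$. If $T_r\ne1$, we replace $\beta_r$ by the trivial character, as \eqref{untwist} allows.

\smallskip
{\sc Step 6.} {\sl Conclusion.}

Let $\alpha\in\Irr(\la v\ra)$ lie under $\xi$, and let $Q_0$ be its stabilizer in $Q$. Then $\xi$ is induced from a character $\alpha\cdot\varphi$ of $\la v\ra Q_0$, with $\varphi\in\Irr(Q_0)$. Let $w\in\la v\ra$ have order equal to the product of the distinct primes dividing $o(\alpha)$, and let $\alpha'$ be a faithful linear character of $\la w\ra$. The $2$-groups $\Sigma$ and $Q$ act on $\la\alpha\ra$ and on $\la\alpha'\ra$ through the same tame elements. Hence $Q_0=\CB_Q(w)$, and for $\rho\in\Sigma$,
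\begin{equation}\label{same}
\rho\xi=\xi\iff\rho(\alpha'\times\varphi)\text{ is $Q$-conjugate to }\alpha'\times\varphi .
\end{equation}

If $r_0$ does not exist, or does not divide $o(w)$, put $O=1$. Otherwise, lift $w_{r_0}\in E$ to an element $(w_1,\dots,w_k)$ of order $r_0$ in $X^k$. The $r_0'$-group $B=Y\la w_{r_0'}\ra Q$ normalizes the subgroup generated by this element. Fix an integer $a$ of order $(r_0-1)_{2'}$ modulo $r_0$. In each $B$-orbit of factors, choose one factor $i$. If $w_i=1$, put $o_i=1$. If not, $({\rm O}_{r_0})$ provides $o_i\in X$ of order $(r_0-1)_{2'}$ which is fixed by the stabilizer of the factor $i$ and conjugates $w_i$ to $w_i^a$. Transporting the $o_i$ by $B$, we obtain an element of $X^k$. Let $O$ be the subgroup of $E$ generated by its image. Then $O$ centralizes $B$ and induces on $\la w_{r_0}\ra$ the odd part of its automorphism group, faithfully.

Now define
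$$\bar H=Y\la w\ra\,(O\times Q)\qquad\text{and}\qquad\xi_1=(\beta\times\alpha'\times\varphi)^{\bar H},$$
where we induce from $Y\times\la w\ra\times Q_0$. The group $\bar H$ is solvable and contains $Z$. By the Clifford correspondence, $\xi_1$ is irreducible, and it lies over $\omega$.

For $r\in\pi_2$, the odd part of $\Lambda_r$ fixes $\xi_1$. Indeed, its wild elements fix $\alpha'$, and its tame elements act on $\alpha'$ as elements of $O$. For $r\in\pi$, the group $\Lambda_r$ acts only on the factor $\beta_r$, which is $\bar H$-invariant. Finally, $O$ has odd order, so by \eqref{same} an element of $\Sigma$ fixes $\xi_1$ exactly when it fixes $\xi$. By Step 5 and \eqref{xi}, the stabilizer of $\xi_1$ in $\tL$ is the right-hand side of \eqref{stab}. The corresponding subgroup $H$ of $G$ is proper, because $G/N$ is not solvable.
\end{proof}

\begin{proof}[Proof of Theorem A, assuming Theorem C]
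Let $K$ be the smallest normal subgroup of $G$ with solvable quotient. If $G/K$ is not nilpotent, the result is Step 1 of the proof of \cite[Theorem 4.7]{BKNT}, which uses no hypothesis on simple groups. So assume that $G/K$ is nilpotent. Then $K>1$, because primitive characters of nilpotent groups are linear. Let $K/N\cong S^k$ be a chief factor of $G$.

Step 2 of the same proof gives the result whenever this one group $S$ satisfies the inductive Feit condition. By \cite[Theorems C and 5.1]{BKNT}, we may therefore assume that $S$ is neither alternating nor sporadic.

By Lemma \ref{exactlemma}, we may also assume that no character attached to a chief factor of $G$ has an exact pair. By Theorem C, each attached character is then small, unless it belongs to an alternating or a sporadic group. The outer automorphism groups of these are $2$-groups. So Proposition \ref{count} applies.
\end{proof}

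\section{Groups of Lie type}

In this section we prove Theorem C for the characters of $X=\bG^F$, where $\bG$ is a simple, simply connected algebraic group in characteristic $p$, $F$ is a Steinberg endomorphism, and $X$ is quasi-simple. We refer to \cite{GM} for the standard facts of Deligne--Lusztig theory.

\subsection{Notation}
Let $\bG\le\bG^+$ be a regular embedding, put $X^+=(\bG^+)^F$, and let $\theta^+\in\Irr(X^+)$ lie over $\theta\in\Irr(X)$. Let $\bG^*$ be the dual group of $\bG$, which is adjoint, and let $\theta$ lie in the rational Lusztig series $\cE(X,s)$. Recall that if all simple factors of $\CB^\circ_{\bG^*}(s)$ are of classical type (which excludes ${}^2B_2$), then $\theta^+$ is determined by its multiplicities in the Deligne--Lusztig characters.

In type $A$, we have $X^+={\rm GL}_n(\varepsilon q)$ with $\varepsilon=\pm1$. Then $\theta^+$ is labelled by a function $\kappa$ from $\overline\FF_p^\times$ to the set of partitions. It is invariant under $x\mapsto x^{\varepsilon q}$, and its support is the set of eigenvalues of a lift of $s$. Multiplying $\theta^+$ by a linear character translates $\kappa$ by an element $z$ with $z^{q-\varepsilon}=1$. Galois automorphisms and field and graph automorphisms act on $\kappa$ through power maps.

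Let $\bT^*$ be a maximal torus containing $s$, let $W$ be its Weyl group, and let $\Gamma$ be the group of graph automorphisms of the algebraic group $\bG^*$. Let $W_\theta$ be the stabilizer of $s$ in $W\rtimes\Gamma$. In type $A$, each element of this stabilizer permutes the eigenvalues by a map $x\mapsto zx^{\pm1}$, and we keep in $W_\theta$ only the elements that preserve $\kappa$. Put
$$\bS^*=\CB_{\bT^*}(W_\theta)^\circ\qquad\text{and}\qquad\bL^*=\CB_{\bG^*}(\bS^*).$$
The torus $\bS^*$ is central in $\CB^\circ_{\bG^*}(s)$ and does not depend on $\bT^*$. So $\bL^*$ is an $F$-stable Levi subgroup containing $\CB^\circ_{\bG^*}(s)$. We call $\theta$ {\bf rigid} if $\bS^*=1$.

To make all automorphisms algebraic, we use restriction of scalars, as in \cite{Di} and \cite{Ru}. Write $F=\gamma F_0^f$, where $\gamma$ is a graph automorphism. Here $F_0$ is the standard Frobenius map over $\FF_p$, or the exceptional isogeny when $\bG$ has one. Let $\bH=\bG^f$, with the endomorphism
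$$F'(g_1,\dots,g_f)=(F_0\gamma(g_f),F_0(g_1),\dots,F_0(g_{f-1})).$$
Then $g\mapsto(g,F_0(g),\dots,F_0^{f-1}(g))$ identifies $X$ with $\bH^{F'}$. This identification respects Levi subgroups, Deligne--Lusztig characters and Lusztig series. The automorphism $F_0$ of $X$ is induced by $(g_1,\dots,g_f)\mapsto(g_2,\dots,g_f,\gamma^{-1}(g_1))$. In this way $\Aut(X)$ acts on $\bH$ by algebraic automorphisms that commute with $F'$.

\subsection{Non-rigid characters}

\begin{pro}\label{nonrigid}
If $\theta$ is not rigid, then $\theta$ has an exact pair.
\end{pro}

\begin{proof}
(a) Let $\bL<\bG$ be dual to $\bL^*$, and put $L=\bL^F$. We also write $\bL$ for the corresponding Levi subgroup of $\bH$. Fix a prime $\ell\nmid p|X||A|$. For a parabolic subgroup $\bV\rtimes\bL$ of $\bH$, let
$$\bY_\bV=\{g\bV\mid g^{-1}F'(g)\in\bV F'(\bV)\}.$$
Since $\CB^\circ_{\bG^*}(s)\le\bL^*$, the part of $H^*_c(\bY_\bV,\overline\Q_\ell)$ that belongs to $\cE(L,s)$ is concentrated in degree $\dim\bY_\bV$, and it does not depend on $\bV$. (See \cite[\S11]{BR} and \cite[Theorems 1.1 and 1.3]{BDR}.)

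We claim that $\theta=\pm R_\bL^\bG(\psi)$ for some $\psi\in\cE(L,s)$. Outside type $A$, we have $\CB_{\bG^*}(s)\le\bL^*$, and $\pm R_\bL^\bG$ is a bijection $\cE(L,s)\to\cE(X,s)$, by a theorem of Lusztig. In type $A$, the same theorem for $\bG^+$ gives $\theta^+=\pm R_{\bL^+}^{\bG^+}(\psi^+)$, where $\psi^+$ has label $\kappa$. The elements of $\CB_{\bG^*}(s)$ that preserve $\kappa$ lie in $\bL^*$. Hence $\theta^+$ and $\psi^+$ are fixed by the same linear characters of $X^+/X$. So their restrictions to $X$ and $L$, which are multiplicity-free, have the same number of constituents. By the concentration in one degree, $\pm R_\bL^\bG$ sends each constituent of $(\psi^+)_L$ to a character, and the claim follows.

The construction of $\bL^*$ is canonical and is unchanged when $s$ is replaced by another generator of $\la s\ra$. Therefore $\theta$ determines $(\bL,\psi)$ up to $X$-conjugacy, compatibly with $\Aut(X)$ and with $\cG$. Also, the stabilizer of $(\bL,\psi)$ in $X$ is $L$, because $\bL^*$ contains the stabilizer of $s$ (in type $A$, of $s$ and $\kappa$). Let $M$ be the stabilizer of $(\bL,\psi)$ in $A$. Then $A=\bar XM$, and $M\cap\bar X$ is the image of $L$.

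\smallskip
(b) We show that $\bV$ can be chosen $M$-stable. Let $\bS\le\ZB^\circ(\bL)$ be the subtorus of $\bG$ that corresponds to $\bS^*$ under a $W\rtimes\Gamma$-invariant identification of the rational cocharacter spaces. Its centralizer is $\bL$. An element of $M$ that stabilizes a factor $\bG$ of $\bH$ induces on it an algebraic automorphism preserving $(\bL,\psi)$. Modulo $\bL^*$, the dual automorphism is represented by an element of $W_\theta$. So this element of $M$ centralizes $\bS$.

In one factor from each $M$-orbit of factors, choose a generic cocharacter of $\bS$, and transport it by $M$ to the other factors. We obtain an $M$-fixed cocharacter of $\bH$ with centralizer $\bL$. It defines an $M$-stable $\bV$.

\smallskip
(c) Suppose that $\bV$ is $M$-stable. Then $(X\times L)\rtimes M$ acts on $\bY_\bV$. Let $\mathcal M$ be the $\psi$-isotypic part of the cohomology, which as an $(X\times L)$-module affords $\theta\otimes\bar\psi$. If $\mathcal N$ is an $M$-module whose restriction to $L$ affords $\psi$, then $X\rtimes M$ acts on $\mathcal M\otimes_L\mathcal N$, and this action factors through $A=\bar XM$. Conversely, if $\mathcal N'$ affords $\tilde\theta$, then $\mathcal N'\cong\mathcal M\otimes_L\Hom_X(\mathcal M,\mathcal N')$. We obtain a bijection $R_\bV$ from the extensions of $\psi$ to $M$ onto the extensions of $\theta$ to $A$. It preserves the character of $Z_A$ and commutes with multiplication by $\Lin(A)$. Up to a global sign, it is given by a formula whose coefficients are the Lefschetz numbers of $\bY_\bV$ divided by $|L|$. These are rational \cite[Proposition 3.3]{DL}, so $R_\bV$ commutes with $\cG$.

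We need that $R_\bV=R_{\bV'}$ for any two $M$-stable choices. The isomorphism in \cite[Theorem 1.3]{BDR} is obtained from the variety
$$\{(g\bV,g'\bV')\mid g^{-1}g'\in\bV\bV',\ g'^{-1}F'(g)\in\bV'F'(\bV)\}.$$
Its cohomology is compared with those of $\bY_\bV$ and $\bY_{\bV'}$ by means of closed immersions, the shift $(g,g')\mapsto(g',F'(g))$, and affine fibrations. All these maps commute with $M$, and automorphisms act trivially on the top cohomology of an affine space. So the isomorphism is $M$-equivariant, and $R_\bV=R_{\bV'}$.

\smallskip
(d) Write $\tilde\theta=R_\bV(\tilde\psi)$. Let $U$ be the stabilizer of $\bL$ in $A$, and put $\mu=\tilde\psi^U$. The restriction of $\mu$ to $U\cap\bar X$ comes from $\psi^{\NB_X(\bL)}$, which is irreducible by (a). If $U=A$, then $L$ would be a proper normal subgroup of $X$, hence central, and $\psi$ would be $X$-invariant. This contradicts (a). So Definition \ref{exact}(i) holds.

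Let $\sigma\in\cG$. If either equation in Definition \ref{exact}(ii) holds for some $\eps$, then $\psi^\sigma=\psi^x$ for some $x\in\NB_X(\bL)$, by (a) and Clifford's theorem. In this case $x$ normalizes $M$, and $\tilde\psi^\sigma=\tilde\psi^x\eps'$ for some $\eps'\in\Lin(A)$. Hence $\mu^\sigma=\mu\eps'$. The group $\bV'=x\bV x^{-1}$ is $M$-stable, so (c) gives
$$\tilde\theta^\sigma=R_\bV(\tilde\psi^x)\,\eps'=R_{\bV'}(\tilde\psi)\,\eps'=\tilde\theta\eps' .$$
By Gallagher's theorem, each of the two equations in Definition \ref{exact}(ii) is thus equivalent to $\eps=\eps'$.
\end{proof}

\subsection{Rigid characters}
We begin with the defining prime, where rigidity is not needed.

\begin{lem}\label{defining}
The prime $p$ satisfies Definition \ref{small}(c) if $p\ge7$, and also if $p$ is odd and $\bG$ has type $A$.
\end{lem}

\begin{proof}
By Tiep and Zalesski \cite{TZ}, a unipotent element $u$ of a finite reductive group in good odd characteristic $p$ is conjugate to $u^{a^2}$ whenever $p\nmid a$. Let $h\in\Aut(X)_\theta$ be a $t$-element with $t\ne p$. If $p\le5$, the odd elements of $I_p$ are wild, and it suffices to take $h=1$. Let $g\in X\rtimes\la h\ra$, with $p$-part $u\in X$. The $p'$-part of $g$ is a semisimple automorphism of $\bH$. Its group of fixed points is connected and reductive, contains $u$, and has $p$ as a good prime. Since the odd elements of $I_p$ are squares, they fix the class of $g$. So they fix $\theta$ strongly.

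Now let $p\ge7$, and let $v$ and $B$ be as in $({\rm O}_p)$. By \cite[Theorems 1.1--1.3]{Se} (see also \cite{Mc}), $v$ lies in a good $A_1$-subgroup of $\bH$. These subgroups share a one-dimensional unipotent subgroup containing $v$, and are conjugate under the unipotent radical $\mathbf R$ of $\CB_\bH(v)$. Their cocharacters $c$, normalized so that $c(a)vc(a)^{-1}=v^{a^2}$ for $a\in\FF_p^\times$, form a single regular $\mathbf R$-orbit. This orbit depends only on $\la v\ra$, so it is stable under $B$ and under the $\FF_p$-structure defined by $F'$.

By the Lang--Steinberg theorem, the members defined over $\FF_p$ form a regular orbit of the $p$-group $\mathbf R^{F'}$. By Glauberman's lemma \cite[(13.8)]{Is}, the $p'$-group $B$ fixes one of them, say $c$. The image under $c$ of the odd part of $\FF_p^\times$ is the required subgroup.
\end{proof}

\begin{pro}\label{rigid}
If $\theta$ is rigid and $\bG$ is not of type $A$, then $\theta$ is small.
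\end{pro}

\begin{proof}
(a) We first bound $o(s)$. Represent $s$ by a point of the fundamental alcove of $\bG^*$. Rigidity says that this point is the only fixed point of its stabilizer in the affine Weyl group extended by all automorphisms of the affine diagram. So it is the barycentre of $j$ vertices that form an orbit of a group of such automorphisms. If $n$ is the common coefficient of these vertices in the highest root, then $o(s)$ divides $jn$. Outside type $A$, we have $j\le4$ and $n\le6$, and $j=3$ only occurs in types $D_4$ and $E_6$, with $n\le2$. Hence the odd part of $o(s)$ divides $15$.

\smallskip
(b) Let $r\ge7$ with $r\ne p$. We show that $r$ satisfies \ref{small}(b). The prime $r$ is good and does not divide $o(s)|\ZB(\bG)|$. By \cite[Theorem 5.1]{GH} and \cite[Theorem A]{Ge1}, the restrictions of the characters in $\cE(X,s)$ to the $r$-regular elements form a basic set for a union of $r$-blocks. Any $\sigma\in I_r$ preserves $\cE(X,s)$ and fixes these restrictions. So $\sigma$ fixes $\theta$.

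Let $h\in\Aut(X)_\theta$ be a $t$-element, where $t\ne r$. The decomposition matrix of the basic set is $h$-equivariant and invertible over $\Z$. Hence its submatrix on the $h$-fixed rows and columns is invertible modulo $t$. So some $h$-fixed irreducible Brauer character $\phi$ occurs in $\theta$ with multiplicity prime to $t$.

Let $\theta'$ extend $\theta$ to $X\rtimes\la h\ra$, and write $\theta'^\sigma=\theta'\eps$. Then $\theta'$ and $\theta'\eps$ agree on the $r$-regular elements. Multiplication by $\la\eps\ra$ permutes the extensions of $\phi$ freely and preserves their multiplicities in $\theta'$. Thus $o(\eps)$ divides the multiplicity of $\phi$ in $\theta$, and $\eps=1$.

\smallskip
(c) By Lemma \ref{defining}, it remains to show that a wild $\sigma\in I_r$ fixes $\theta$ when $r\in\{3,5\}$. By (a), $\sigma$ fixes the $o(s)$-th roots of unity. The fields of values of unipotent characters have $2$-power degree \cite{Ge2}. If $F$ is a Frobenius map, then the Jordan decomposition of $\Irr(X^+)$ commutes with $\cG$ \cite{SV}, and so $\sigma$ preserves the $X^+$-orbit of $\theta$. For the Suzuki and Ree groups, either $s=1$ or $\CB_{\bG^*}(s)$ has type $A$. In both cases $\sigma$ fixes $\theta$.

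We now have $\theta^\sigma=\theta^\delta$ for a diagonal automorphism $\delta$. The group of outer diagonal automorphisms is a $2$-group, except in type $E_6$. So we may assume that $\bG$ has type $E_6$, and that $s\ne1$, since unipotent characters are $X^+$-invariant. The graph automorphism of $\bG^+$ that acts on the root datum as $-w_0$ sends each Deligne--Lusztig character to its complex conjugate. As $\CB^\circ_{\bG^*}(s)$ is of classical type, it sends $\theta^+$ to its complex conjugate. Hence $\theta$ is fixed by the composite of complex conjugation with an automorphism that inverts the outer diagonal automorphisms. Applying this composite to $\theta^\sigma=\theta^\delta$ gives $\theta^\sigma=\theta^{\delta^{-1}}$. So $\sigma^2$ fixes $\theta$, and therefore so does $\sigma$.
\end{proof}

\begin{pro}\label{typeA}
If $\theta$ is rigid and $\bG$ is of type $A$, then $\theta$ is small.
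\end{pro}

\begin{proof}
Let $d$ be the order of the group $Z_\kappa$ of translations that preserve $\kappa$. The rational cocharacters of $\bS^*$ are the functions on the support of $\kappa$, modulo constants, that are invariant under $Z_\kappa$ and change sign under every map $x\mapsto z/x$ preserving $\kappa$. Since $\bS^*=1$, either the support is one coset of $Z_\kappa$, or such a map fixes each coset of $Z_\kappa$ in the support. In both cases, $c=x^{2d}$ is the same for all $x$ in the support.

The element $c$ lies in the group $C$ of $(q-\varepsilon)$-th roots of unity. Multiplying $\theta^+$ by a linear character changes $c$ by an element of $C^{2d}$, and every element of $C^{2d}$ arises in this way. So the class of $c$ in $C/C^{2d}$ is fixed by every $\sigma\in\cG$ that fixes $\theta$.

Let $r\ne p$ be an odd prime. If $r$ divides the order of this class, then $\zeta_r\in\Q(\theta)$. Otherwise, we may choose $\theta^+$ so that $c$ has order prime to $r$. Then the $r$-part of each $x$ in the support lies in $Z_\kappa$. Hence $I_r$ preserves $\kappa$ and fixes $\theta^+$. We show that in this case $r$ satisfies \ref{small}(b). By Lemma \ref{defining}, this will complete the proof.

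We follow the use of generalized Gelfand--Graev characters in \cite[\S4]{CS}. By Kawanaka \cite[3.2.18]{Ka}, there are a $p$-subgroup $P\le X$ and $\xi\in\Irr(P)$ with $[(\theta^+)_P,\xi]=1$, such that the $X^+$-class of $(P,\xi)$ is stable under $\Aut(X)$. Exactly one constituent of $(\theta^+)_X$ lies over $\xi$. After conjugating in $X^+$, we may assume that it is $\theta$. Any $\sigma\in I_r$ fixes $\xi$, and hence $\theta$. The same uniqueness shows that $\Aut(X)_\theta$ is generated by the automorphisms induced by $(X^+)_\theta$, together with the stabilizer $B$ of $(P,\xi)$ in $\Aut(X)_\theta$.

Let $t\ne r$ be a prime. The $t$-part of $\eps_\sigma$ is a character of $\Aut(X)_\theta$, and we check that it is trivial on both of these subgroups. The Clifford correspondent of $\theta^+$ is a $\sigma$-fixed extension of $\theta$ to $(X^+)_\theta$, which deals with the first. Let $h\in B$ be a $t$-element, and let $\theta'$ extend $\theta$ to $X\rtimes\la h\ra$. The restriction of $\theta'$ to $P\rtimes\la h\ra$ has a unique constituent $\xi'$ over $\xi$, and $\xi'$ extends $\xi$. This group has order prime to $r$, so $\sigma$ fixes $\xi'$. If $\theta'^\sigma=\theta'\eps$, then $\xi'=\xi'\eps$, and therefore $\eps=1$.
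\end{proof}

\section{Exceptional covering groups}

We now finish the proof of Theorem C. We regard $\PSL_3(2)$ as $\PSL_2(7)$, and $\PSU_4(2)$ as ${\rm PSp}_4(3)$. By Section 5, we may assume that $S$ is the Tits group, or that $S$ is one of
\begin{gather*}
\PSL_3(4),\ \PSU_4(3),\ \PSU_6(2),\ \Sp_6(2),\ \Omega_7(3),\ \Omega_8^+(2),\\
G_2(3),\ G_2(4),\ F_4(2),\ {}^2B_2(8),\ {}^2E_6(2)
\end{gather*}
and $\theta$ is non-trivial on the exceptional part of the Schur multiplier. We use the following information from \cite{Atlas}.

\begin{enumerate}[\rm(E1)]
\item $\ZB(X)$ is a $\{2,3\}$-group, and $\Out(X)_\theta$ is a $2$-group. (When $|\Out(S)|$ is not a power of $2$, its odd part is $3$. The elements of order $3$ then have no non-trivial fixed point on the exceptional part of the multiplier.) In particular, $Z_A$ is a $\{2,3\}$-group.
\item No irreducible character of $S$ has conductor divisible by $9$ or $25$.
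\item If $r\ge7$ and $r^2$ divides $|S|$, then $r=7$ and $S$ is $F_4(2)$ or ${}^2E_6(2)$. In this case the Sylow $7$-subgroups have exponent $7$. If $v$ has order $7$, then $\CB_S(v)=\la v\ra\times L$ with $L\cong\PSL_3(2)$ or $\PSL_3(4)$. Moreover, $\NB_S(\la v\ra)$ has a subgroup $B_0\times L$ of index at most $2$, where $B_0\cong7{:}3$ lies in a subgroup $\PSL_3(2)$ or $\PSL_3(4)$ of $S$.
\end{enumerate}

\begin{lem}\label{cyclic}
Suppose that $r\ge7$ divides $|S|$ exactly once, and that $I_r$ does not fix $\tilde\theta$. Then $\theta$ has an exact pair.
\end{lem}

\begin{proof}
Let $R\le\bar X$ be a Sylow $r$-subgroup of $A$, and put $U=\NB_A(R)$. Then $Z_A\le U<A=\bar XU$. Since $I_r$ moves $\tilde\theta$, it is an exceptional character in a block of defect one. By Brauer's theory of these blocks \cite[Chapter 11]{Na}, there is $\mu\in\Irr(U)$, non-trivial on $R$, such that $\tilde\theta=\pm\mu$ on the $r$-singular elements of $U$.

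This property determines $\mu$, because the non-trivial linear characters of $R$ are linearly independent on $R\smallsetminus\{1\}$. Conversely, $\mu$ determines the block of $\tilde\theta$, and distinct exceptional characters of a block give distinct characters $\mu$. The property is preserved by $\cG$ and by multiplication by $\Lin(A)$. This proves Definition \ref{exact}(ii), and the condition on $Z_A$ is clear.

The group $U/(U\cap\bar X)\cong A/\bar X$ is nilpotent. If $\mu_{U\cap\bar X}$ were reducible, then $\mu\eps=\mu$ for some $1\ne\eps\in\Lin(A)$, by \cite[Theorem 6.22]{Is}. This would give $\tilde\theta\eps=\tilde\theta$, which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Propositions \ref{nonrigid}, \ref{rigid} and \ref{typeA}, only the characters above remain. By Lemma \ref{cyclic}, we may assume that every $r\ge7$ with $r^2\nmid|S|$ satisfies \ref{small}(b). We show that $\theta$ is then small.

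Let $r\in\{3,5\}$. If $\theta$ is non-trivial on the $r$-part of $\ZB(X)$, then $r$ satisfies \ref{small}(a). Otherwise, $\theta$ is a character of a central extension of $S$ by an $r'$-group. Let $\sigma\in I_r$ be wild. By (E2), $\sigma$ fixes every class of $S$, and we may choose the conjugating element to be an $r$-element. An $r$-element that centralizes an $r'$-element modulo a central $r'$-subgroup centralizes it. So $\sigma$ fixes every class of the extension, and $r$ satisfies \ref{small}(c).

It remains to treat $r=7$ in the situation of (E3). Let $v$ and $B$ be as in $({\rm O}_7)$. The subgroup $B_0$ is determined by $\la v\ra$, so $B$ normalizes it. Elements of order $3$ in $\PSL_3(2)$ and $\PSL_3(4)$ lift to elements of order $3$ in every central extension. Hence the inverse image of $B_0$ in $X$ has seven Hall $7'$-subgroups, each of the form $\ZB(X)\times\la o\ra$ with $o$ of order $3$. They are permuted regularly by $\la v\ra$, so $B$ normalizes one of them, by Glauberman's lemma.

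By (E1) and (E3), the group $\mathbf O^2(B)$ is induced by elements of $\la o\ra\times L$. As $L$ is perfect, these centralize $o$ in $X$. The $2$-group $B/\mathbf O^2(B)$ acts on the coset $o\ZB(X)_3$, which has odd size, and so it has a fixed point there. This proves $({\rm O}_7)$.

Finally, let $g\in A$ have $7$-part $v\ne1$. Applying $({\rm O}_7)$ to the group generated by the $7'$-part of $g$, we see that the odd elements of $I_7$ fix the class of $g$. So they fix $\tilde\theta$, and $7$ satisfies \ref{small}(c).
\end{proof}

\section{Failure of the inductive Feit condition}

Let $X$ be the universal covering group of a simple group, and let $\chi\in\Irr(X)$. Conditions (i) and (ii) of \cite[Definition 3.1]{BKNT} require a self-normalizing subgroup $U<X$, whose $X$-class is stable under all of $\Aut(X)$, and a character $\mu\in\Irr(U)$ with $\Q(\mu)=\Q(\chi)$. We show that these two requirements cannot always be met.

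\begin{proof}[Proof of Theorem B]
Let $q=2^f$. The group $X=\Sp_4(q)$ has trivial Schur multiplier. It has a maximal torus $T=C_{q-1}\times C_{q+1}$, whose relative Weyl group $C_2\times C_2$ acts by inverting the two factors separately. A faithful linear character of $T$ is in general position, so its Deligne--Lusztig character is $\pm\chi$ for some $\chi\in\Irr(X)$. An element of $\cG$ fixes $\chi$ if and only if it acts as $\pm1$ on the $(q-1)$-th roots of unity and as $\pm1$ on the $(q+1)$-th roots of unity. Thus
$$\Q(\chi)=\Q(\zeta_{q-1}+\zeta_{q-1}^{-1},\ \zeta_{q+1}+\zeta_{q+1}^{-1}),$$
which has conductor $q^2-1$, because $q\ge8$.

Suppose that $(U,\mu)$ exists. Then $q^2-1$ divides $|U|$. Also, $\NB_{\Aut(X)}(U)$ is a proper subgroup of $\Aut(X)$ which supplements $X$. So it lies in a maximal subgroup $M$ of $\Aut(X)$ with $X\not\le M$. By \cite[\S14]{As} (see also \cite[Table 8.14]{BHR}), $M\cap X$ is one of
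$$[q^4]{:}C_{q-1}^2,\quad C_{q-1}^2{:}D_8,\quad{}^2B_2(q),\quad C_{q+1}^2{:}D_8,\quad C_{q^2+1}{:}4,\quad\Sp_4(q_0),$$
where $q=q_0^k$ for a prime $k$. The first three groups have order prime to $q+1$, and the next two have order prime to $q-1$. In the last case $k\ge3$, since $f$ is odd. Then the odd part of $|\Sp_4(q_0)|$ is
$$(q_0^2-1)(q_0^4-1)<q_0^6-1\le q^2-1 .$$
So $q^2-1$ does not divide $|M\cap X|$, a contradiction.
\end{proof}

The obstruction comes from the exceptional graph automorphism, which does not preserve the Galois orbit of $\chi$. The same character is not rigid, so by Proposition \ref{nonrigid} it does have an exact pair. It remains open whether the inductive Feit condition becomes true for all simple groups if the class of $U$ is only required to be stable under the automorphisms that preserve the Galois orbit of $\chi$. It also remains open whether the subgroup $H$ in Theorem A can always be chosen self-normalizing.

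\begin{thebibliography}{BKNT}

\bibitem[AC]{AC} G. Amit and D. Chillag, On a question of Feit concerning character values of finite solvable groups, {\it Pacific J. Math.} {\bf 122} (1986), 257--261.

\bibitem[As]{As} M. Aschbacher, On the maximal subgroups of the finite classical groups, {\it Invent. Math.} {\bf 76} (1984), 469--514.

\bibitem[Atlas]{Atlas} J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, {\it Atlas of Finite Groups}, Clarendon Press, Oxford, 1985.

\bibitem[BKNT]{BKNT} R. Boltje, A. Kleshchev, G. Navarro and P. H. Tiep, A reduction theorem for the Feit conjecture, {\it J. Eur. Math. Soc.} (2025), DOI 10.4171/JEMS/1742; arXiv:2507.19618.

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories and Deligne--Lusztig varieties II, {\it Ann. of Math.} {\bf 185} (2017), 609--670.

\bibitem[BR]{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, {\it Publ. Math. IH\'ES} {\bf 97} (2003), 1--59.

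\bibitem[Br]{Br} R. Brauer, Representations of finite groups, in {\it Lectures on Modern Mathematics, Vol. I}, Wiley, New York, 1963, 133--175.

\bibitem[BHR]{BHR} J. N. Bray, D. F. Holt and C. M. Roney-Dougal, {\it The Maximal Subgroups of the Low-Dimensional Finite Classical Groups}, Cambridge University Press, 2013.

\bibitem[CS]{CS} M. Cabanes and B. Sp\"ath, Equivariant character correspondences and inductive McKay condition for type A, {\it J. Reine Angew. Math.} {\bf 728} (2017), 153--194.

\bibitem[DL]{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, {\it Ann. of Math.} {\bf 103} (1976), 103--161.

\bibitem[Di]{Di} F. Digne, Descente de Shintani et restriction des scalaires, {\it J. London Math. Soc.} {\bf 59} (1999), 867--880.

\bibitem[Fe]{Fe} W. Feit, Some consequences of the classification of finite simple groups, {\it Proc. Sympos. Pure Math.} {\bf 37} (1980), 175--181.

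\bibitem[FT]{FT} P. Ferguson and A. Turull, On a question of Feit, {\it Proc. Amer. Math. Soc.} {\bf 97} (1986), 21--22.

\bibitem[Ge1]{Ge1} M. Geck, Basic sets of Brauer characters of finite groups of Lie type II, {\it J. London Math. Soc.} {\bf 47} (1993), 255--268.

\bibitem[Ge2]{Ge2} M. Geck, Character values, Schur indices and character sheaves, {\it Represent. Theory} {\bf 7} (2003), 19--55.

\bibitem[GH]{GH} M. Geck and G. Hiss, Basic sets of Brauer characters of finite groups of Lie type, {\it J. Reine Angew. Math.} {\bf 418} (1991), 173--188.

\bibitem[GM]{GM} M. Geck and G. Malle, {\it The Character Theory of Finite Groups of Lie Type: A Guided Tour}, Cambridge University Press, 2020.

\bibitem[Is]{Is} I. M. Isaacs, {\it Character Theory of Finite Groups}, AMS Chelsea, Providence, 2006.

\bibitem[Ka]{Ka} N. Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, {\it Adv. Stud. Pure Math.} {\bf 6} (1985), 175--206.

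\bibitem[Mc]{Mc} G. J. McNinch, Optimal ${\rm SL}(2)$-homomorphisms, {\it Comment. Math. Helv.} {\bf 80} (2005), 391--426.

\bibitem[Na]{Na} G. Navarro, {\it Characters and Blocks of Finite Groups}, Cambridge University Press, 1998.

\bibitem[Ru]{Ru} L. Ruhstorfer, Jordan decomposition for the Alperin--McKay conjecture, {\it Adv. Math.} {\bf 394} (2022), 108031.

\bibitem[Se]{Se} G. M. Seitz, Unipotent elements, tilting modules, and saturation, {\it Invent. Math.} {\bf 141} (2000), 467--502.

\bibitem[SV]{SV} B. Srinivasan and C. R. Vinroot, Galois group action and Jordan decomposition of characters of finite reductive groups with connected center, {\it J. Algebra} {\bf 558} (2020), 708--727.

\bibitem[Ta]{Ta} C. Tapp, Inductive Feit and Galois--McKay conditions for some small-rank simple groups of Lie type, arXiv:2507.21650.

\bibitem[TZ]{TZ} P. H. Tiep and A. E. Zalesski, Unipotent elements of finite groups of Lie type and realization fields of their complex representations, {\it J. Algebra} {\bf 271} (2004), 327--390.

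\end{thebibliography}

\end{document}
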